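\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\kb}{\Bbbk}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Hom}{\textup{Hom}}

\begin{document}

\title[On Artin's problem for finitely generated division algebras]{On Artin's problem for finitely generated division algebras: Solvable groups, finite presentations and finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Artin's question whether the left and right degrees of an extension of division rings coincide, under the hypothesis that both division rings are finitely generated. First we show that the answer is negative over every field, and that every pair of integers greater than one occurs as the pair of degrees. The examples are explicit. The larger ring is the division ring of fractions of the group algebra of a solvable group with three generators, and the smaller one is an isomorphic copy of it. Next we obtain the same degrees in a division ring generated by the group algebra of a finitely presented group. As an application, we construct a hereditary artinian ring of Coxeter type $I_2(5)$ whose residue division algebras are finitely generated and amenable.
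\end{abstract}

\maketitle

\section{Introduction}

A division ring $D$ is a vector space over a division subring $E$ in two ways. Thus the extension $E\subset D$ has a left degree $[D:E]_\ell$ and a right degree $[D:E]_r$, and E.~Artin asked whether these are always equal. They are equal if $D$ is finite dimensional over its center, and also for the finite Galois extensions of \cite{J}. Cohn \cite{C1} found an extension of degree two on one side and of infinite degree on the other. Schofield \cite{S1} then showed that any two integers greater than one can occur.

These constructions introduce infinitely many generators. In Schofield's solution the division rings are unions of infinite towers of universal constructions, in which the two sides are corrected in turn. In contrast, the division algebras that arise from groups, Lie algebras and noncommutative geometry are usually finitely generated. It is therefore natural to ask Artin's question for finitely generated division algebras. The constructions above do not answer it, and we know of no earlier finitely generated example with different finite degrees.

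In this paper, we give such examples over an arbitrary field $\kb$. Fix integers $2\le m\le n$, and let
\[\Delta=\ZZ^n\rtimes\ZZ=\langle\, x_a\ (a\in\ZZ/n),\ y \mid x_ax_b=x_bx_a,\ \ yx_ay^{-1}=x_{a+1}\,\rangle .\]
The restricted wreath product $\Gamma=\Delta\wr\ZZ$ is a torsion-free solvable group. We write $x_{j,a},y_j$ for the generators of the $j$-th copy of $\Delta$, and $t$ for the element that shifts $j$ to $j+1$. The group algebra $\kb\Gamma$ is an Ore domain.

\smallskip

Our first main result describes a subalgebra of its division ring of fractions.

\begin{thm}\label{intro1} (Theorem \ref{thm solvable})
Let $D$ be the division ring of fractions of $\kb\Gamma$, which is generated by $x_{-1,0}$, $y_{-1}$ and $t$. Let $E$ be the division subalgebra generated by $x_{-1,0}$, $y_{-1}$ and $ut$, where
\[u=x_{1,0}+y_0\,x_{1,1}+\sum_{b=2}^{m-1}y_0^{\,n+b}\,x_{1,b}.\]
Then $E\cong D$, and
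\[[D:E]_r=m \qquad\text{and}\qquad [D:E]_\ell=n.\]
\end{thm}

Passing to opposite algebras interchanges the two degrees, and an extension of degree one on either side is trivial. So we obtain the complete list of finite degrees. Moreover, the examples are amenable in the sense of Elek \cite{E}.

\begin{corollary}\label{intro2} (Corollary \ref{cor all})
For every field $\kb$ and any two integers greater than one, there is an extension of finitely generated amenable division $\kb$-algebras which has these integers as its left and right degree.
\end{corollary}

Next we strengthen the finiteness condition. Replacing the top group $\ZZ$ of the wreath product by Thompson's group yields our second main result.

\begin{thm}\label{intro3} (Theorem \ref{thm fp})
There are a finitely presented group $\Gamma'$, a division algebra $D$ containing $\kb\Gamma'$ and generated by it, and a division subalgebra $E\cong D$, such that $[D:E]_r=m$ and $[D:E]_\ell=n$.
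\end{thm}

\begin{remark}
The asymmetry comes from a single computation. The element $u$ lies in a tensor product of two division algebras, where it has tensor rank $m$, whereas $u^{-1}$ has tensor rank $n$. We conjugate by the infinite product of the translates of $u$. This defines an endomorphism whose right degree is the rank of $u$ and whose left degree is the rank of $u^{-1}$.
\end{remark}

\subsection{Finite representation type}
A connected hereditary finite dimensional algebra with two simple modules and of finite representation type has $3$, $4$ or $6$ indecomposable modules \cite{DR}. Dowbor, Ringel and Simson \cite{DRS} showed that, for artinian rings, the existence of the other Coxeter types $I_2(p)$ is a question about the dimensions of a bimodule and of its iterated duals. Schofield realized the type $I_2(5)$, which has five indecomposable modules, by his universal methods \cite[Chapter 13]{S2}. Our smallest example with different degrees turns out to be of this type.

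\begin{thm}\label{intro4} (Theorem \ref{thm I25})
Let $E\subset D$ be as in Theorem \ref{intro1}, with $m=2$ and $n=3$. Then the hereditary artinian ring
$\left[\begin{smallmatrix}D&D\\0&E\end{smallmatrix}\right]$
has exactly five finitely generated indecomposable right modules, up to isomorphism.
\end{thm}

\subsubsection*{Related work}
The history of Artin's problem is described in \cite{C2}. For dimension questions in division rings built from finitely many Ore extensions and finite extensions, see \cite{S3}. Infinite tensor products of finite dimensional division algebras go back to K\"othe \cite{K}. The idea of defining an endomorphism by an infinite product of translates of one element comes from operator algebras. It is due to Cuntz \cite{Cu}, and the index of such endomorphisms is studied in \cite{CP}. In that setting the element is unitary, so that it has the same tensor rank as its inverse.

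\smallskip

The paper has three further sections. In section \ref{sect 2} we construct the endomorphism on an infinite tensor product and compute its two degrees. Section \ref{sect 3} extends it to wreath products, and contains the proofs of Theorem \ref{intro1}, Corollary \ref{intro2} and Theorem \ref{intro3}. Theorem \ref{intro4} is the subject of section \ref{sect 4}.

\section{An endomorphism of an infinite tensor product}\label{sect 2}

We keep $\kb$, $m$, $n$ and $\Delta$ fixed from now on. For subsets $V,V'$ of a ring, $VV'$ denotes the additive group generated by all products $vv'$. The index $a$ of $x_a$ is always read modulo $n$. We will repeatedly use the following observation.

\begin{lemma}\label{lem circ}
For $1\le r\le n$, the determinant of $(x_{a-b})_{0\le a,b<r}$ is nonzero in $\kb[x_0,\dots,x_{n-1}]$. The same holds for $(x_{a+b})_{0\le a,b<n}$.
\end{lemma}

\begin{proof}
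In the first matrix the variable $x_0$ fills the diagonal and occurs nowhere else, so $x_0^r$ has coefficient $1$ in the determinant. The second matrix is a column permutation of the first one with $r=n$.
\end{proof}

Let $X$ be a set containing $\NN=\{0,1,2,\dots\}$. Let $\Delta^{(X)}$ be the restricted direct product of copies $\Delta_j$ of $\Delta$, for $j\in X$, with generators $x_{j,a},y_j$. Its group algebra is
\[R=\bigotimes_{j\in X}\kb\Delta_j ,\]
where only finitely many factors of an elementary tensor differ from $1$. Every finite subproduct is an iterated skew Laurent extension of $\kb$, and hence $R$ is a domain.

Denote by $\tau_j$ the conjugation by $y_j$. It shifts the $x_{j,a}$ cyclically and fixes the other generators. Let $Z_j$ be the subalgebra of $\kb\Delta_j$ generated by $y_j^{\pm n}$ and by the $\tau_j$-invariant Laurent polynomials in the $x_{j,a}$. Then $Z=\bigotimes_j Z_j$ is central in $R$. We let $K$ be its field of fractions, and we define
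\[F=R\otimes_ZK,\qquad A_j=\kb\Delta_j\otimes_{Z_j}K,\qquad P_j=K[x_{j,0},\dots,x_{j,n-1}]\subset A_j .\]

\begin{lemma}\label{lem F}
With this notation, the following hold.
\begin{itemize}
\item[(a)] $F=\bigotimes_{j\in X}A_j$ over $K$, and every $K$-subalgebra of $F$ is a division algebra.
\item[(b)] $P_j$ is a Galois extension of $K$ of degree $n$ whose group is generated by $\tau_j$. The elements $x_{j,0},\dots,x_{j,n-1}$ form a $K$-basis of $P_j$.
\end{itemize}
\end{lemma}

\begin{proof}
The tensor decomposition of $F$ follows from those of $R$ and $Z$. Every nonzero Laurent polynomial in the $x_{j,a}$ divides a nonzero invariant one, namely the product of its $n$ shifts. Thus inverting the nonzero invariants yields the rational function field $\kb(x_{j,0},\dots,x_{j,n-1})$, which has degree $n$ over its fixed field. It follows that $\dim_KP_j=n$ and $A_j=\bigoplus_{b=0}^{n-1}P_jy_j^b$. Therefore every element of $F$ is algebraic over $K$. Since $F$ is a central localization of a domain, it is a domain, and (a) follows.

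In particular, $P_j$ is a field of degree $n$ over $K$ with a $K$-automorphism of order $n$, so it is Galois. If $\sum_ac_ax_{j,a}=0$ with $c_a\in K$, then $\sum_ac_ax_{j,a+b}=0$ for all $b$. By Lemma \ref{lem circ}, all $c_a$ vanish.
\end{proof}

We filter $F$ by the division subalgebras
\[G_s=\bigotimes_{j\in X\setminus\{s+1,s+2,\dots\}}A_j\quad(s\ge-1),\qquad\quad H_s=G_{s-1}P_s\cong G_{s-1}\otimes_KP_s\quad(s\ge0).\]
Then $G_{s-1}\subset H_s\subset G_s$, and $F$ is the union of this chain. Every $K$-basis of $P_s$ is both a left and a right basis of $H_s$ over $G_{s-1}$. We write $W_s\subset P_s$ for the $K$-span of $x_{s,0},\dots,x_{s,m-1}$.

\begin{definition}\label{def theta}
For $s\ge1$, let
\[u_s=x_{s,0}+y_{s-1}x_{s,1}+\sum_{b=2}^{m-1}y_{s-1}^{\,n+b}x_{s,b}\ \in A_{s-1}P_s,\]
and put $U_0=1$ and $U_s=u_1u_2\cdots u_s$. We define a $K$-algebra endomorphism $\theta\colon F\to F$ by
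\[\theta(z)=U_s\,z\,U_s^{-1}\qquad\text{for } z\in G_{s-1},\ s\ge 0 .\]
\end{definition}

The element $u_{s+1}$ involves only the factors $s$ and $s+1$, so it commutes with $G_{s-1}$. Hence $\theta$ is well-defined. Note that $U_s\in H_s$. We set
\[L_s=\theta(G_{s-1})=U_sG_{s-1}U_s^{-1}\subset H_s\qquad\text{and}\qquad L=\theta(F)=\bigcup_sL_s .\]

The next lemma is the only place where the form of $u_s$ is used.

\begin{lemma}\label{lem step}
Let $s\ge0$ and $u=u_{s+1}$. Then
\begin{itemize}
\item[(a)] $G_s\,u\subset W_{s+1}G_s$,
\item[(b)] $W_s\,u\,G_s=W_{s+1}G_s$,
\item[(c)] $G_s\,u^{-1}P_s=H_{s+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
We abbreviate $x_a=x_{s,a}$, $y=y_s$ and $x'_a=x_{s+1,a}$. The $x'_a$ commute with $G_s$, and
\[u=\sum_{b=0}^{m-1}x'_b\,\kappa_b\,y^b,\]
where $\kappa_0=\kappa_1=1$ and $\kappa_b=y^n\in K^\times$ for $b\ge2$. This shows (a).

Since $x_ay^b=y^bx_{a-b}$, we have
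\[x_a\,u=\sum_{b=0}^{m-1}x'_b\,(\kappa_by^b\,x_{a-b})\qquad(0\le a<m).\]
The matrix of coefficients, with rows indexed by $b$, is the product of the diagonal matrix with entries $\kappa_by^b$ and the matrix $(x_{a-b})$. By Lemma \ref{lem circ} it is invertible over $G_s$. Thus the $x_au$ form a right $G_s$-basis of $W_{s+1}G_s$, which proves (b).

To show (c), observe that $u$ lies in the commutative rational function field $C(y)\subset F$, where $C=\kb(x'_0,\dots,x'_{n-1})$. Hence we can write
\[u^{-1}=\sum_{b=0}^{n-1}y^bv_b\qquad\text{with } v_b\in C(y^n)\subset P_{s+1}.\]
We claim that $v_0,\dots,v_{n-1}$ is a $K$-basis of $P_{s+1}$. We expand in powers of $y$ over $C$. Then $y^bv_b$ consists of those terms of $u^{-1}$ whose exponent is congruent to $b$ modulo $n$. Because $u\equiv x'_0+x'_1y \pmod{y^n}$, it follows that $v_b$ is a power series in $y^n$ with constant term
\[\frac{1}{x'_0}\Big(-\frac{x'_1}{x'_0}\Big)^{b}.\]
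Therefore the constant term of $\det\big(\tau_{s+1}^i(v_b)\big)_{0\le i,b<n}$ is the product of $\prod_i(x'_i)^{-1}$ and the Vandermonde determinant of the $n$ elements $-x'_{i+1}/x'_i$. These elements are distinct, so the determinant is nonzero. Since $\tau_{s+1}$ fixes $K$, the $v_b$ are linearly independent over $K$, and the claim follows.

Now the $v_b$ form a left $G_s$-basis of $H_{s+1}$, and
\[u^{-1}x_a=\sum_{b=0}^{n-1}(x_{a+b}\,y^b)\,v_b\qquad(0\le a<n).\]
The matrix of coefficients is the product of $(x_{a+b})$ and the diagonal matrix with entries $y^b$. It is invertible over $G_s$, again by Lemma \ref{lem circ}. So the $u^{-1}x_a$ form a left $G_s$-basis of $H_{s+1}$, and this proves (c).
\end{proof}

\begin{prop}\label{prop base}
The extension $L\subset F$ has the following bases.
\begin{itemize}
\item[(a)] The elements $x_{0,0},\dots,x_{0,m-1}$ form a right $L$-basis of $F$.
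\item[(b)] The elements $x_{0,0},\dots,x_{0,n-1}$ form a left $L_s$-basis of $H_s$ for every $s\ge0$. In particular, they form a left $L$-basis of $F$.
\end{itemize}
\end{prop}

\begin{proof}
(a) First we show by induction that, for all $s\ge0$,
\begin{equation}\label{eq right}
W_0\,U_s\,G_{s-1}=W_s\,G_{s-1}.
\end{equation}
This is clear for $s=0$. Let $u=u_{s+1}$. Since $u$ commutes with $G_{s-1}\subset G_s$, we have $uG_s=G_{s-1}uG_s$. Using the induction hypothesis and Lemma \ref{lem step}(b), we get
\[W_0U_{s+1}G_s=W_0U_sG_{s-1}\,u\,G_s=W_sG_{s-1}\,u\,G_s=W_s\,u\,G_s=W_{s+1}G_s .\]

The right hand side of \eqref{eq right} has right dimension $m$ over $G_{s-1}$. Hence the $m$ elements $x_{0,a}U_s$, with $0\le a<m$, are right linearly independent over $G_{s-1}$. Equivalently, the $x_{0,a}$ are right linearly independent over $L_s=U_sG_{s-1}U_s^{-1}$. This holds for all $s$, so they are right linearly independent over $L$.

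Now let $z\in F$, and choose $s\ge1$ with $z\in G_{s-1}$. Since $U_{s-1}\in G_{s-1}$, Lemma \ref{lem step}(a) and \eqref{eq right} yield
\[zU_s\in G_{s-1}u_s\subset W_sG_{s-1}=W_0U_sG_{s-1}.\]
Multiplying by $U_s^{-1}$ on the right gives $z\in W_0L_s$. As $K\subset L$, the elements $x_{0,0},\dots,x_{0,m-1}$ span $F$ over $L$ on the right.

(b) Here we show that, for all $s\ge0$,
\begin{equation}\label{eq left}
G_{s-1}\,U_s^{-1}P_0=H_s .
\end{equation}
For $s=0$ this is the definition of $H_0$. With $u=u_{s+1}$ we have $G_su^{-1}=G_su^{-1}G_{s-1}$. Thus the induction hypothesis and Lemma \ref{lem step}(c) give
\[G_sU_{s+1}^{-1}P_0=G_s\,u^{-1}G_{s-1}U_s^{-1}P_0=G_s\,u^{-1}G_{s-1}P_s=G_s\,u^{-1}P_s=H_{s+1}.\]
Multiplying \eqref{eq left} on the left by $U_s\in H_s$, we obtain $L_sP_0=H_s$. On the other hand, conjugation by $U_s$ is an automorphism of $H_s$ that maps $G_{s-1}$ onto $L_s$, and so $[H_s:L_s]_\ell=n$. Therefore the $n$ spanning elements $x_{0,a}$ form a basis. The last statement follows by taking the union over $s$.
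\end{proof}

\begin{example}
Let $m=2$ and $n=3$, and write $x_a=x_{0,a}$. Each extension $L_s\subset H_s$ has degree $3$ on both sides. The right degree drops in the union because of the relation
\[x_2=x_0\,\theta(g_0)+x_1\,\theta(g_1),\qquad\text{where}\quad g_0=\frac{x_0x_2-x_1^2}{x_0^2-x_1x_2},\quad g_1=\frac{x_0x_1-x_2^2}{x_0^2-x_1x_2}.\]
Indeed, $\theta(g_i)=u_1g_iu_1^{-1}$ and $x_au_1=x_{1,0}\,x_a+x_{1,1}\,y_0\,x_{a-1}$. So the relation is equivalent to the two identities $x_2=x_0g_0+x_1g_1$ and $x_1=x_2g_0+x_0g_1$. By Proposition \ref{prop base}(b), there is no nontrivial relation between $x_0,x_1,x_2$ with coefficients from $L$ on the left.
\end{example}

\section{Division algebras of wreath products}\label{sect 3}

The algebra $F$ is not finitely generated. In this section we adjoin a group that permutes its tensor factors, and we show that $\theta$ extends with the same two degrees.

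\begin{definition}
An action of a group $Q$ on $X$ is called \emph{admissible} if
\begin{itemize}
\item[(i)] $Q$ has a total order that is invariant under left and right multiplication, and
\item[(ii)] for every $g\in Q$ there is an integer $d(g)$ such that $g(j)=j+d(g)$ for all sufficiently large $j\in\NN$.
\end{itemize}
\end{definition}

Fix an admissible action, and let $\Gamma_Q=\Delta^{(X)}\rtimes Q$ be the corresponding wreath product. The group $Q$ acts on $R$ and preserves $Z$, so it acts on $F$. Let $\widehat D$ be the ring of all series $\sum_{g\in Q}z_g\,g$ with $z_g\in F$ and well-ordered support, with multiplication determined by $gz=g(z)g$. By the theorem of Mal'cev and Neumann, $\widehat D$ is a division ring \cite[\S14]{L}. It contains $\kb\Gamma_Q$, and we denote by $D$ the division subring generated by $\kb\Gamma_Q$. Note that $F\subset D$.

\begin{lemma}\label{lem cocycle}
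For $g\in Q$, the element $c_g=U_{s+d(g)}\,g(U_s)^{-1}\in F^\times$ does not depend on $s$ when $s$ is large. The formula
\[\theta\Big(\sum_g z_g\,g\Big)=\sum_g\theta(z_g)\,c_g\,g\]
extends $\theta$ to an endomorphism of $\widehat D$, and $\theta(D)\subset D$.
\end{lemma}

\begin{proof}
For large $s$ we have $g(u_{s+1})=u_{s+1+d(g)}$, which gives the first statement. Let $z\in F$ and $g,h\in Q$. Clearly $d(gh)=d(g)+d(h)$. Taking $s$ large, we get
\[c_g\,g(\theta(z))\,c_g^{-1}=U_{s+d(g)}\,g(z)\,U_{s+d(g)}^{-1}=\theta(g(z))\]
and
\[c_g\,g(c_h)=U_{s+d(h)+d(g)}\,g(U_{s+d(h)})^{-1}\,g(U_{s+d(h)})\,gh(U_s)^{-1}=c_{gh}.\]
Hence $\theta$ is multiplicative on the monomials $zg$. It is additive and preserves supports, and each coefficient of a product of two series is a finite sum. So $\theta$ is an endomorphism of $\widehat D$. Finally, $\theta(D)$ is generated as a division ring by $L$ and the elements $c_gg$, all of which lie in $D$.
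\end{proof}

We put $\widehat E=\theta(\widehat D)$ and $E=\theta(D)$. Thus $E\cong D$. Conjugation by $\theta(g)=c_gg$ preserves $F$, and it preserves $L$ because $\theta(g)\theta(z)\theta(g)^{-1}=\theta(g(z))$.

\begin{prop}\label{prop ascent}
The elements $x_{0,0},\dots,x_{0,m-1}$ form a right $E$-basis of $D$, and the elements $x_{0,0},\dots,x_{0,n-1}$ form a left $E$-basis of $D$.
\end{prop}

\begin{proof}
Write $x_a=x_{0,a}$. Every element of $\widehat D$ has a unique expression $\sum_gz_g\,\theta(g)$ with $z_g\in F$ and well-ordered support, and it lies in $\widehat E$ if and only if all $z_g$ lie in $L$. By Proposition \ref{prop base}(a), we can write $z_g=\sum_{a<m}x_ae_{g,a}$ with unique $e_{g,a}\in L$. Hence
\[\sum_gz_g\,\theta(g)=\sum_{a<m}x_a\Big(\sum_ge_{g,a}\,\theta(g)\Big),\]
and $x_0,\dots,x_{m-1}$ is a right $\widehat E$-basis of $\widehat D$. In particular, these elements are right linearly independent over $E$.

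It remains to show that they span $D$. Left multiplication defines a ring homomorphism
\[\psi\colon\widehat D\to M_m(\widehat E),\qquad zx_a=\sum_{b<m}x_b\,\psi(z)_{ba}.\]
Let $S=\psi^{-1}(M_m(E))$. A matrix over the division ring $E$ that is invertible over $\widehat E$ is not a zero divisor, and so it is invertible over $E$. Therefore $S$ is a division subring of $\widehat D$. It contains $F$, by Proposition \ref{prop base}(a). It also contains each $\theta(g)$, since
\[\theta(g)\,x_a=\big(\theta(g)x_a\theta(g)^{-1}\big)\theta(g)\in\sum_{b<m}x_bL\,\theta(g).\]
Now $g=c_g^{-1}\theta(g)$ shows that $Q\subset S$, and thus $D\subset S$. Since $1\in\sum_{a<m}x_aL$, every $z\in D$ satisfies $z=z\cdot1\in\sum_{a<m}x_aE$.

For the left basis we write the series in the form $\sum_g\theta(g)z_g$, and we expand each $z_g$ according to Proposition \ref{prop base}(b). This shows that $x_0,\dots,x_{n-1}$ is a left $\widehat E$-basis of $\widehat D$. Right multiplication then defines a homomorphism $\widehat D\to M_n(\widehat E)$. The preimage of $M_n(E)$ is again a division ring. It contains $F$, and it contains $\theta(g)$ because $x_a\theta(g)=\theta(g)\big(\theta(g)^{-1}x_a\theta(g)\big)$. We conclude as before.
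\end{proof}

\subsection{Solvable groups}
Let $X=\ZZ$, and let $Q=\langle t\rangle$ act by $t(j)=j+1$. This action is admissible, and $\Gamma_Q=\Gamma=\Delta\wr\ZZ$.

\begin{thm}\label{thm solvable}
The algebra $\kb\Gamma$ is an Ore domain with division ring of fractions $D$. As division $\kb$-algebras, $D$ is generated by $x_{-1,0},\,y_{-1},\,t$, and its subalgebra $E\cong D$ is generated by $x_{-1,0},\,y_{-1},\,u_1t$. Moreover, $[D:E]_r=m$ and $[D:E]_\ell=n$.
\end{thm}

\begin{proof}
The skew Laurent polynomial ring $\bigoplus_iFt^i$ is a left and right principal ideal domain, so every element of $D$ is a fraction $pq^{-1}$ of two of its elements. There is a nonzero $z\in Z$ such that $pz$ and $qz$ lie in $\kb\Gamma$. Indeed, $(ft^i)z=f\,t^i(z)\,t^i$, so we can take for $z$ a product of translates of the denominators of the coefficients. Thus $pq^{-1}=(pz)(qz)^{-1}$ is a right fraction of elements of $\kb\Gamma$. By symmetry, every element of $D$ is also a left fraction.

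The elements $x_{-1,0},y_{-1},t$ generate the group $\Gamma$, and hence they generate $D$. The first two lie in $G_{-1}$, on which $\theta$ is the identity. Furthermore,
\[c_t=(u_1u_2\cdots u_{s+1})(u_2\cdots u_{s+1})^{-1}=u_1,\]
so $\theta(t)=u_1t$. This gives the generators of $E$. The degrees are given by Proposition \ref{prop ascent}.
\end{proof}

Following \cite{E}, a $\kb$-algebra is called \emph{amenable} if, for every finite subset $S$ and every $\epsilon>0$, it has a nonzero finite dimensional $\kb$-subspace $V$ such that $\dim(V+SV)\le(1+\epsilon)\dim V$.

\begin{corollary}\label{cor all}
For any two integers greater than one, there is an extension of finitely generated amenable division $\kb$-algebras which has these integers as its left and right degree.
\end{corollary}

\begin{proof}
The anti-automorphism $g\mapsto g^{-1}$ of $\kb\Gamma$ extends to $D$. It maps $E$ onto a subalgebra isomorphic to $D^{\textup{op}}\cong D$, over which the two degrees are interchanged. So by Theorem \ref{thm solvable} it suffices to see that $D$ is amenable.

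This is the argument of \cite{E}. Write a finite subset of $D$ as $S=\{p_1q^{-1},\dots,p_rq^{-1}\}$ with $p_i,q\in\kb\Gamma$. The solvable group $\Gamma$ is amenable, so the span $W$ of a suitable F\o lner set satisfies $\dim(qW+\sum_ip_iW)\le(1+\epsilon)\dim W$. Then $V=qW$ has the required property.
\end{proof}

\subsection{Finitely presented groups}
Now let $Q$ be Thompson's group of all increasing piecewise linear homeomorphisms of $[0,1]$ with finitely many breakpoints, all of them dyadic, and with slopes that are powers of $2$. Let $X$ be the set of dyadic rationals in $(0,1)$. We need the following facts from \cite[\S\S3--4]{CFP}. The group $Q$ is finitely presented and has a two-sided invariant total order. It acts transitively on the increasing pairs of points of $X$, and the stabilizer of a point of $X$ is isomorphic to $Q\times Q$.

We also use a theorem of Cornulier \cite[Theorem 1.1]{Co}. It states that the wreath product $\Delta^{(X)}\rtimes Q$ is finitely presented provided that $\Delta$ and $Q$ are finitely presented, the point stabilizers are finitely generated, and $Q$ has finitely many orbits on $X\times X$.

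\begin{thm}\label{thm fp}
The group $\Gamma'=\Delta^{(X)}\rtimes Q$ is finitely presented. The algebra $\kb\Gamma'$ generates a division algebra $D$ that has a division subalgebra $E\cong D$ with $[D:E]_r=m$ and $[D:E]_\ell=n$.
\end{thm}

\begin{proof}
There are three orbits on $X\times X$, so Cornulier's theorem applies. We identify $j\in\NN$ with the point $1-2^{-j-1}$ of $X$. Near $1$, an element $g\in Q$ has the form $z\mapsto1-2^{-d}(1-z)$ for an integer $d$. Thus $g(j)=j+d$ for large $j$, and the action is admissible. The result now follows from Proposition \ref{prop ascent}.
\end{proof}

\begin{remark}
The group $\Gamma$ is solvable but not finitely presented, and $\Gamma'$ is finitely presented but not solvable. We do not know whether both properties can be achieved at once.
\end{remark}

\section{An application in finite representation type}\label{sect 4}

In this section, $E\subset D$ is the extension of Theorem \ref{thm solvable}. For an extension of division rings $B\subset A$, we let $A^\vee$ be the set of left $B$-linear maps $A\to B$. It is an $A$-$B$-bimodule via $(a\lambda b)(z)=\lambda(za)b$. We first compute one more dimension.

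\begin{lemma}\label{lem dual}
The $D$-$E$-bimodule $D^\vee$ has left dimension $1$ and right dimension $n$.
\end{lemma}

\begin{proof}
The right dimension is $[D:E]_\ell=n$. For the left dimension we proceed in three steps.

First consider $G_{s-1}\subset H_s=G_{s-1}\otimes_KP_s$, and let $\rho=\textup{id}\otimes\textup{Tr}_{P_s/K}$. Choose bases $(p_i)$ and $(p_i^*)$ of $P_s$ that are dual for the trace form. For any left $G_{s-1}$-linear map $\mu\colon H_s\to G_{s-1}$, the element $d=\sum_ip_i^*\mu(p_i)$ satisfies $\rho(p_jd)=\mu(p_j)$, and so $\mu=d\rho$. Thus the dual of this extension has left dimension $1$. Conjugating by $U_s$, we see that the same holds for $L_s\subset H_s$.

Next consider $L\subset F$. Let $\lambda\in F^\vee$ be the coordinate function of $x_{0,0}$ in the left basis $(x_{0,a})$, and let $\mu\in F^\vee$ be arbitrary. For large $s$, all $\mu(x_{0,a})$ lie in $L_s$. By Proposition \ref{prop base}(b), both $\lambda$ and $\mu$ then map $H_s$ into $L_s$. The first step yields $d\in H_s$ such that $\mu$ and $d\lambda$ agree on $H_s$. In particular they agree on the basis, and hence $F^\vee=F\lambda$.

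Finally, the $x_{0,a}$ also form a left $E$-basis of $D$. So we can identify $F^\vee$ with the set of those elements of $D^\vee$ that map $F$ into $L$, and this set spans $D^\vee$ over $E$ on the right. It therefore suffices to show that
\[E'=\{e\in E\mid\lambda e\in D\lambda\}\]
is equal to $E$. The set $E'$ is a subring. It is closed under inverses, because $\lambda e=d\lambda$ with $e\ne0$ implies $d\neq0$ and $\lambda e^{-1}=d^{-1}\lambda$. It contains $L$ by the second step. Let $w=\theta(t)$. For $z\in F$ we have
\[(w^{-1}\lambda w)(z)=\lambda(zw^{-1})\,w=w^{-1}\lambda(wzw^{-1})\,w\in L .\]
Thus $w^{-1}\lambda w\in F^\vee=F\lambda$, and hence $w\in E'$. Since $L$ and $w$ generate $E$, the proof is complete.
\end{proof}

We recall the reflection functors of \cite{DR,DRS}. Let $M$ be an $A$-$B$-bimodule over division rings, of finite right dimension $r$. A \emph{representation} of $M$ is a $B$-linear map $\varphi\colon V\otimes_AM\to V'$, where $V$ and $V'$ are finite dimensional right vector spaces over $A$ and $B$. Its dimension vector is $(\dim V,\dim V')$. The representations are the finitely generated right modules over $\left[\begin{smallmatrix}A&M\\0&B\end{smallmatrix}\right]$.

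Suppose that $M$ also has finite left dimension, and let $M'=\Hom_A(M,A)$. This is a $B$-$A$-bimodule whose right dimension is the left dimension of $M$. Since $V\otimes_AM\cong\Hom_A(M',V)$, the inclusion of $\ker\varphi$ corresponds to a representation $\ker\varphi\otimes_BM'\to V$ of $M'$. The inverse construction is given by a cokernel. We obtain a bijection from the isomorphism classes of indecomposable representations of $M$, except the simple one of dimension $(0,1)$, to those of $M'$, except the simple one of dimension $(1,0)$. On dimension vectors it acts by
\begin{equation}\label{eq refl}
(p,q)\mapsto(rp-q,\,p).
\end{equation}

\begin{thm}\label{thm I25}
Let $m=2$ and $n=3$. Then $\Lambda=\left[\begin{smallmatrix}D&D\\0&E\end{smallmatrix}\right]$ is a hereditary, left and right artinian ring with exactly five finitely generated indecomposable right modules, up to isomorphism. Their dimension vectors are
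\[(0,1),\quad(1,2),\quad(1,1),\quad(2,1),\quad(1,0).\]
\end{thm}

\begin{proof}
Let $M_0={}_DD_E$ and $M_{i+1}=M_i'$. Then $M_1\cong{}_ED_D$ and $M_2\cong D^\vee$. By Theorem \ref{thm solvable} and Lemma \ref{lem dual}, the left and right dimensions of $M_0$, $M_1$ and $M_2$ are $(1,2)$, $(3,1)$ and $(1,3)$, respectively. Consequently, $M_3$ has right dimension $1$. Since $\Lambda$ is the triangular matrix ring of $M_0$, it is hereditary and artinian on both sides.

Let $N_0$ be an indecomposable representation of $M_0$ of dimension $(p,q)$. For $i=0,1,2$, let $N_{i+1}$ be the reflection of $N_i$, as long as $N_i$ does not have dimension $(0,1)$. If $N_i$ has dimension $(0,1)$ for some $i\le3$, then $N_0$ is determined by $i$ up to isomorphism. Otherwise, \eqref{eq refl} shows that $N_1$, $N_2$ and $N_3$ have the dimensions
\[(2p-q,\,p),\qquad(p-q,\,2p-q),\qquad(p-2q,\,p-q),\]
and the structure map of $N_3$ is surjective. As $M_3$ has right dimension $1$, this gives $p-2q\ge p-q$. Thus $q=0$, and $N_0$ is the simple representation of dimension $(1,0)$. So there are at most five indecomposable modules.

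Conversely, we apply the inverse reflections to the simple representation of dimension $(0,1)$ of $M_1$, $M_2$ and $M_3$. The dimension vectors change as follows.
\[(0,1)\mapsto(1,2),\qquad(0,1)\mapsto(1,1)\mapsto(1,1),\qquad(0,1)\mapsto(1,3)\mapsto(3,2)\mapsto(2,1).\]
The vector $(1,0)$ does not occur, so every step is defined and yields an indecomposable representation. Together with the two simple modules, this gives the five modules in the statement.
\end{proof}

\end{document}
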